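\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Oc}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Corners of unsteady water waves]{Corners of unsteady water waves: the Stokes angle and the finite lifespan of angled crests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which corners a two dimensional irrotational water wave can carry when the motion is not assumed steady. For every weak solution with locally finite energy and positive pressure, a crest that persists during a time interval is of one of two kinds. Either its angle is at most $90^\circ$ and its vertex is in free fall, or its angle is exactly $120^\circ$ and the flow near the vertex is the Stokes corner flow. With no persistence assumed, these are the only crest angles at a generic time. We then prove that in deep water, every wave with finite energy, bounded velocity potential and a freely falling crest has a finite lifespan. Hence all such waves with angled crests or cusps given by Wu's wellposedness theorem break down in finite time, and the only corner that can last forever is that of Stokes.
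\end{abstract}

\maketitle

\section{Introduction}

Consider an inviscid, incompressible fluid of unit density that moves irrotationally in the plane under gravity, with vacuum outside it and no surface tension. Let $\Omega(t)$ be the region it fills at time $t$, and $\Sigma(t)=\partial\Omega(t)$ its free surface. In complex notation, the velocity $u$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
\begin{cases}
u_t+(u\cdot\nabla)u+\nabla P=-ig &\text{in }\Omega(t),\\
\dv u=0,\quad \curl u=0 &\text{in }\Omega(t),\\
P=0&\text{on }\Sigma(t),\\
\Sigma(t)\text{ moves with the fluid.}
\end{cases}
\end{equation}

For smooth surfaces this system is locally wellposed in Sobolev spaces \cite{wu97}; see \cite{iptt} for a recent account. Small localized data give global solutions \cite{ip,ad}, while large data can lead to self-intersection \cite{splash}.

Two kinds of solutions with corners are known. The first is steady. Stokes \cite{stokes} argued that a corner of a travelling wave must enclose $120^\circ$. Toland \cite{toland} constructed the wave of greatest height, and Amick, Fraenkel and Toland \cite{aft} and Plotnikov \cite{plot} proved that it has such a corner. Varvaruca and Weiss \cite{vw} treated weak steady solutions; see \cite{dpy} for a recent development.

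The second kind is unsteady. Kinsey and Wu \cite{kw} found an energy $\mathcal E$ that is finite for crests of angle less than $90^\circ$, and Wu \cite{wu} proved local wellposedness in the class $\mathcal E<\infty$. Agrawal \cite{ag1} showed that in this class the singular points fall freely and keep their angles, and that the class contains cusps. C\'ordoba, Enciso and Grubic \cite{ceg1,ceg2} constructed solutions whose corners change their angle. Particular solutions with corners that break down in finite time were given in \cite{ceg2} and, for a drop without gravity, in \cite{ag2}. The class $\mathcal E<\infty$ does not contain the Stokes wave.

This leaves two questions. Is the restriction to acute angles a defect of the method, or is it imposed by the equations? And can a wave with an angled crest exist for all time? As far as we know, the first has been studied only by formal expansions \cite{pp,grant}, by exact and numerical solutions \cite{lh,lp}, or inside the function spaces of an existence theorem. For the second, only the examples just mentioned are available.

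In this paper we answer both questions. A persistent crest either has angle at most $90^\circ$ and falls freely, or it is a Stokes corner (Theorem~\ref{th:class}). We assume no regularity of the velocity or of the path of the vertex, and the two sides of the crest need not be graphs. At a generic time no other crest angle occurs anywhere on the surface (Theorem~\ref{th:generic}). In deep water a freely falling crest always forces breakdown in finite time (Theorem~\ref{th:life}). The mechanism involves no smallness and no special choice of data. In particular, the Stokes angle is the only one that can last forever, whether or not the wave is steady.

The proof of Theorem~\ref{th:class} compares two values of the pressure near the vertex. If the fluid is nearly at rest relative to an accelerating vertex, Bernoulli's law makes the pressure hydrostatic. The balance of momentum in a wedge with free sides allows only half as much. So the relative velocity must have size exactly $r^{1/2}$ at distance $r$ from the vertex, and the kinematic condition permits this only at $120^\circ$. The momentum identity we use is a localized form of the classical virial identity, which Sideris \cite{sid} applied to fluids in vacuum. Rescaling at a stagnation point is standard in the steady theory \cite{vw}.

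The proof of Theorem~\ref{th:life} uses the fact that the velocity potential along a surface particle changes by the action of its path. As in the Hopf--Lax formula, that action is at least the action of free fall. This makes the potential of order $t^3$ on the deepest part of the surface, and the Courant--Lebesgue length--area argument shows that a wave of finite energy cannot sustain it.

We do not address the following points. We classify points at which a tangent sector exists; we do not prove that every singular point has one, as was done for the steady wave in \cite{aft,plot}. We do not decide whether an angle of exactly $90^\circ$ can persist. Finally, Theorem~\ref{th:life} does not say whether the breakdown is a self-intersection or a loss of regularity.

\subsection{Outline of the paper}
In \S\ref{prelim} we define the solutions and corners under consideration. The results are stated in \S\ref{main}. Theorems \ref{th:class}, \ref{th:generic} and \ref{th:life} are proved in \S\ref{proof1}, \S\ref{proof2} and \S\ref{proof3}, and their corollaries in \S\ref{proof4}.

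\subsection{Notation and convention}
We write $z=x+iy$, and $a\cdot b$ is the real inner product. $B_r$ is the open disc of radius $r$ about $0$. The variable $\xi$ denotes position relative to a vertex. A sector $K$ is open and has its vertex at $0$. Its opening is $\theta\in(0,2\pi]$, and $e$ is the unit vector along its bisector, pointing into $K$. We put $\rho=|\xi|$, and $\vartheta$ is the angle from $e$ to $\xi$. The sectors $K_{\pm\eps}$ have the same bisector and opening $\theta\pm\eps$; if $\theta+\eps>2\pi$, then $K_\eps=\C$. The constants $c,C>0$ may change from line to line.

\section{Preliminaries}\label{prelim}

\subsection{Weak and regular solutions}
Throughout, $\Omega(t)$, $t\in I$, is a family of open sets such that $\dist(z,\Omega(t))$ and $\dist(z,\C\setminus\Omega(t))$ are continuous in $(z,t)$. We put $\Oc=\{(z,t):z\in\Omega(t)\}$ and $\chi=1_\Oc$.

\begin{definition}
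A \emph{weak solution} consists of $u$ and $P$ such that $|u|^2$ and $P$ are integrable on bounded subsets of $\Oc$, $P>0$ almost everywhere in $\Oc$, $\curl u=0$ in $\Oc$, and
\begin{equation}\label{weak}
\partial_t\chi+\dv(\chi u)=0,\qquad
\partial_t(\chi u)+\dv(\chi u\otimes u)+\nabla(\chi P)=-ig\chi
\end{equation}
in the sense of distributions.
\end{definition}

Inside $\Oc$ we have $\dv u=0$ and $u_t=-\nabla(P+\frac12|u|^2+gy)$. So $u$ and $P+\frac12|u|^2$ are harmonic in $z$ for almost every $t$, $P$ is superharmonic, and $u$ has a representative that is continuous in $\Oc$.

By the minimum principle, the condition $P>0$ is automatic for the deep water waves defined below, and for bounded drops that are not translating rigidly. It is the form that the Taylor sign condition takes at this level of regularity. Some such condition is needed, since a drop of any shape can fall rigidly with $P=0$.

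\begin{definition}
A \emph{regular solution} consists of $u,P\in C^1(\Oc)$ that satisfy the first two lines of \eqref{euler} and have the following properties. They extend continuously to $\overline\Oc$, with $P=0$ on $\Sigma(t)$ and $P>0$ in $\Oc$. The gradient $\nabla P$ is integrable on bounded subsets of $\Oc$. Every trajectory of $u$ through a point of $\Oc$ exists and stays in $\Oc$ for all $t\in I$.
\end{definition}

Smooth solutions with positive pressure and the Stokes wave of greatest height are regular. So are the solutions of \cite{wu}, as we check in \S\ref{proof4}.

\begin{lemma}\label{reg}
A regular solution is a weak solution, and for compactly supported Lipschitz functions $f(z)$,
\begin{equation}\label{locen}
\frac d{dt}\int_{\Omega(t)}\big(\tfrac12|u|^2+gy\big)f=\int_{\Omega(t)}\big(\tfrac12|u|^2+gy+P\big)\,u\cdot\nabla f .
\end{equation}
If $z_n\in\Omega(t)$ and $z_n\to z\in\Sigma(t)$, then a subsequence of the trajectories through $(z_n,t)$ converges uniformly to a trajectory through $(z,t)$ that stays on the free surface. This holds on a time interval about $t$, and on all of $I$ if $I$ is compact and $u$ is bounded.
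\end{lemma}

\begin{proof}
The flow maps are area preserving diffeomorphisms between the sets $\Omega(t)$. So \eqref{weak} and \eqref{locen} follow by differentiating along trajectories. To integrate the pressure terms by parts, replace $P$ by $(P-\delta)_+$, which vanishes near the surface, and let $\delta\to0$.

The trajectories have a convergent subsequence by the Arzel\`a--Ascoli theorem, and the limit is a trajectory in $\overline\Oc$. If it met $\Oc$, then by uniqueness in $\Oc$ it would stay in $\Oc$, contrary to $z\in\Sigma(t)$.
\end{proof}

\subsection{Waves in deep water}
Let $g>0$. A \emph{deep water wave} on $[0,T]$ is a regular solution with $u$ and $P+gy$ bounded, for which $\Sigma(t)$ is a simple curve in a horizontal strip, running from $x=-\infty$ to $x=+\infty$, and $\Omega(t)$ lies below it. A wave on $[0,\infty)$ is one that has these properties on every $[0,T]$. The energy is
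\[
E(t)=\int\Big(\tfrac12\chi|u|^2+gy\,(\chi-1_{\{y<0\}})\Big)\,dx\,dy .
\]
Both terms of the integrand are nonnegative. For an $L$-periodic wave the integral is over one period. Otherwise it is over the plane, and we put $L=\infty$.

Since $\Oc$ is simply connected, there is a velocity potential $\phi$ with
\begin{equation}\label{bern}
\nabla\phi=u,\qquad \phi_t+\tfrac12|u|^2+P+gy=0\qquad\text{in }\Oc.
\end{equation}
The depth of the surface is
\[
D(t)=\max\Big\{0,\ \sup_{\Sigma(t)}(-y)\Big\}.
\]
It is a Lipschitz function of $t$ by Lemma~\ref{reg}.

\begin{lemma}\label{deep}
A deep water wave satisfies $\phi_t\le gD(t)$ in $\Omega(t)$, and $E(t)\le E(0)$.
\end{lemma}

\begin{proof}
The function $P+gy$ is bounded and superharmonic, and it is at least $-gD(t)$ on $\Sigma(t)$. The minimum principle for bounded superharmonic functions gives $P+gy\ge-gD(t)$ in $\Omega(t)$. Now use \eqref{bern}.

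On the plane, and on the cylinder, there are compactly supported cutoffs $0\le\zeta_k\le1$ with $\zeta_k\to1$ and $\|\nabla\zeta_k\|_{L^2}\to0$. On the plane one takes logarithmic cutoffs. Let $E_k$ be the energy with weight $\zeta_k^2$. Since $\frac12|u|^2+gy+P$ is bounded, \eqref{locen} gives $|E_k'|\le C\|\nabla\zeta_k\|_{L^2}E_k^{1/2}$. Integrate and let $k\to\infty$.
\end{proof}

\subsection{Corners}
We shall use the condition
\begin{equation}\label{trap}
z_0\in\Sigma(t),\qquad K_{-\eps}\cap B_r\ \subset\ (\Omega(t)-z_0)\cap B_r\ \subset\ K_\eps .
\end{equation}

\begin{definition}
The point $z_0$ is a \emph{corner} of $\Sigma(t)$, with tangent sector $K$ of opening $\theta\ne\pi$, if for every small $\eps>0$ there is $r>0$ such that \eqref{trap} holds. It is a \emph{crest} if $\theta<\pi$. A corner \emph{persists} on a time interval if $z_0(t)$ and $K(t)$ depend continuously on $t$, and $r$ can be chosen locally uniformly in $t$.
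\end{definition}

For example, a corner persists if it is formed by two $C^1$ arcs that depend continuously on $t$ in $C^1$.

In a sector of opening $2\pi/3$, let
\begin{equation}\label{V}
V(\xi)=\nabla\big(\tfrac23\rho^{3/2}\sin\tfrac32\vartheta\big),\qquad\text{so that}\quad
|V|^2=\rho,\quad (V\cdot e)^2=\tfrac12(\rho-\xi\cdot e).
\end{equation}
The \emph{Stokes corner flow} for the gravity vector $\gamma e$ has velocity $\pm\sqrt\gamma\,V$ and pressure $\gamma(\xi\cdot e-\frac12\rho)$.

\section{The corners of a water wave and their lifespan}\label{main}

\subsection{The corners that can occur}
For a vertex $z_0(t)$ we put
\[
G=\ddot z_0+ig .
\]
Thus $-G$ is the gravity felt by an observer at the vertex, and $G=0$ means free fall.

\begin{theorem}[Classification of persistent corners]\label{th:class}
1. Suppose that a weak solution has a crest that persists on an open interval $I$. Then $z_0\in C^1(I)$, $G$ is a locally finite measure, and exactly one of the following holds.
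\begin{itemize}
\item[(F)] $\theta(t)\le\pi/2$ for all $t\in I$, and $G=0$.
\item[(S)] $\theta(t)=2\pi/3$ for all $t\in I$, $G=-e\,|G|$, and $|G|$ gives positive mass to every subinterval. If $\gamma(t)$ is the density of the absolutely continuous part of $|G|$, then for almost every $t$,
\begin{equation}\label{asym}
u(z_0(t)+\xi,t)=\dot z_0(t)\pm\sqrt{\gamma(t)}\,V(\xi)+o(|\xi|^{1/2})
\end{equation}
as $\xi\to0$ in any smaller sector $K_{-\eps}(t)$.
\end{itemize}
Case {\rm(S)} cannot occur if the flow is symmetric about a fixed vertical line through the vertex.

2. A regular solution has no persistent corner with $\theta>\pi$.
\end{theorem}

Both cases occur: (F) in \cite{wu}, and (S) for the Stokes wave. The theorem is local, and it also holds for $g=0$.

It follows that the angle $\pi/2$ in \cite{kw,wu} is a threshold of the equations. If the initial surface has a crest with $\pi/2<\theta<\pi$ and $\theta\ne2\pi/3$, then no weak solution keeps that crest for any positive time.

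The next result assumes nothing about the behavior of corners in time.

\begin{theorem}[Corners at a generic time]\label{th:generic}
For every weak solution there is a dense $G_\delta$ set of times at which every crest of $\Sigma(t)$ has $\theta\le\pi/2$ or $\theta=2\pi/3$. For a regular solution the same holds for every corner.
\end{theorem}

Other angles may appear at exceptional times, as the computations in \cite{lp} suggest.

\subsection{The lifespan of a freely falling crest}

\begin{theorem}[Finite lifespan]\label{th:life}
There is a universal constant $C$ with the following property. Consider a deep water wave on $[0,T]$, and suppose that there is a path $z_0(t)\in\Sigma(t)$ with $\ddot z_0=-ig$. If $T_0>0$ satisfies
\begin{equation}\label{T0}
\begin{gathered}
\sup_{\Sigma(0)}|y|\le gT_0^2,\qquad |\dot z_0(0)|\le gT_0,\\
\osc\phi(\cdot,0)\le g^2T_0^3,\qquad \Big(1+\frac{gT_0^2}L\Big)E(0)\le g^4T_0^6,
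\end{gathered}
\end{equation}
then $T\le CT_0$.
\end{theorem}

Such a $T_0$ exists whenever $E(0)<\infty$ and $\phi(\cdot,0)$ is bounded. We call these data \emph{admissible}. Since \eqref{euler} is reversible, the lifespan is finite in the past as well.

\begin{corollary}\label{cor:forever}
Suppose that a deep water wave with admissible data exists on $[0,\infty)$ and has a corner that persists for all $t>0$. Then its angle is $120^\circ$ at all times, and {\rm(S)} holds.
\end{corollary}

We recall Wu's result \cite[Theorem 3.9]{wu}, where $g=1$. Let $\Psi(\cdot,t)$ be the Riemann map of the lower half plane onto $\Omega(t)$, with boundary values $Z(\alpha',t)$. Data with $\mathcal E(0)<\infty$, whose velocity and $1/Z_{,\alpha'}-1$ are in $L^2(d\alpha')$, have a solution on a time interval that depends only on $\mathcal E(0)$. It solves \eqref{euler} as long as the surface is a simple curve. The singular points of the surface, which include its corners and cusps, are the zeros of $1/Z_{,\alpha'}$.

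\begin{corollary}\label{cor:wu}
Consider admissible data in the class of \cite{wu}, with at least one singular point. The solution cannot be continued, with $\mathcal E$ bounded and the surface a simple curve, to any interval $[0,T]$ with $T>CT_0$.
\end{corollary}

\begin{remark}
Let $0<\nu<1/2$. Take the fluid at rest, with $\Psi(w)-w\to0$ at infinity and
\[
\Psi'(w)=\Big(\frac{(w-i)^2}{w(w-2i)}\Big)^{1-\nu}.
\]
The fraction has real part at least $3/4$ in the lower half plane and equals $1+O(w^{-2})$ at infinity. So the surface is a Lipschitz graph with one crest, of angle $\nu\pi$. The data are admissible, and $\mathcal E(0)<\infty$.

If this surface is dilated by a factor $r$, then by \cite{wu}, Corollary~\ref{cor:wu} and scaling, the lifespan is comparable to $\sqrt{r/g}$. Thus an arbitrarily small crest released from rest breaks down in an arbitrarily short time, in contrast with the global existence theory for small smooth data.
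\end{remark}

The work \cite{kw} was motivated by the contact of the surface with a vertical wall. By reflection, a wave in a deep tank with vertical walls is a periodic deep water wave that is symmetric about each wall. A contact angle $\beta\ne\pi/2$ corresponds to a corner of opening $2\beta$.

\begin{corollary}\label{cor:wall}
If a contact angle $\beta\ne\pi/2$ at a vertical wall persists, then $\beta\le\pi/4$ and the contact point falls freely. For admissible data it cannot persist for all time.
\end{corollary}

\section{The proof of Theorem~\ref{th:class}}\label{proof1}

The change of variables $z\mapsto z+igt^2/2$ removes gravity and leaves $G$ unchanged. So in this section and the next we take $g=0$ and $G=\ddot z_0$. When $z_0$ is locally Lipschitz we put
\[
v(\xi,t)=u(z_0(t)+\xi,t)-\dot z_0(t),
\]
and we regard $\chi$ and $P$ as functions of $(\xi,t)$. Then \eqref{weak} gives
\begin{equation}\label{frame}
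\partial_t\chi+\dv(\chi v)=0,\qquad\text{and}\qquad
\partial_tv+\nabla H=-G\quad\text{inside the fluid},
\end{equation}
where $H=P+\frac12|v|^2$ is harmonic in $\xi$. Given a test function $\eta(t)\ge0$ with $\int\eta=1$, a bar denotes the time average against $\eta$. For instance, $\bar P(\xi)=\int\eta P\,dt$ and $\bar G=\langle G,\eta\rangle$.

\subsection{The motion of the vertex}

\begin{lemma}\label{virial}
Let $0<\theta<\pi$ and $\eps\le\frac12\min(\theta,\pi-\theta)$. Suppose that a weak solution satisfies \eqref{trap} for all $t\in I$, with $K,\eps,r$ fixed and $z_0(t)$ continuous. Then $z_0$ is locally Lipschitz, and $G$ is a measure with
\begin{equation}\label{cone}
|G|\le-C\,G\cdot e .
\end{equation}
For $R\le r/C$ and $0\le\eta\in C_0^\infty(I)$,
\begin{gather}
\int\eta\int_{\{\xi\cdot e<R\}}\chi\big((v\cdot e)^2+P\big)\,d\xi\,dt
=\int\eta''J_R\,dt-\int\eta\,m_R\,d(G\cdot e),\label{vir}\\
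\int\eta\int_{B_R}\chi\big(|v|^2+P\big)\,d\xi\,dt\le C\Big(R^4\int|\eta''|\,dt+R^3\int\eta\,d|G|\Big).\label{morrey}
\end{gather}
Here $J_R=\frac12\int\chi\,(R-\xi\cdot e)_+^2\,d\xi$, and $m_R$ is the continuous representative of $\int\chi\,(R-\xi\cdot e)_+\,d\xi$. The integrals in $\xi$ are restricted to $B_r$, and $C$ depends only on $\theta$.
\end{lemma}

\begin{proof}
Let $e_\pm$ be the rotations of $e$ through $\pm(\pi-\theta)/8$, and let $n$ be one of $e,e_+,e_-$. On $K_\eps$ we have $\xi\cdot n\ge\kappa|\xi|$, with $\kappa=\sin((\pi-\theta)/8)$. The assertions are local in time. So we may assume that $|z_0(t)-z_*|\le\delta:=\kappa r/20$ for a fixed $z_*$.

Let $a(t)\le z_0(t)\cdot n+5\delta$ be Lipschitz, and put $\ell=(a(t)-z\cdot n)_+$. By \eqref{trap}, a point of $\Omega(t)$ with $|z-z_*|<r/2$ and $\ell>0$ satisfies $|z-z_*|<r/3$. We may therefore use $\ell$ and $\ell^2$, restricted to $|z-z_*|<r/2$, as test functions in \eqref{weak}. With $J=\frac12\int\chi\ell^2$ and $m=\int\chi\ell$, we get
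\begin{gather*}
\dot J=\dot a\,m-\int\chi\ell\,u\cdot n,\qquad \dot m=\int_{\{\ell>0\}}\chi\,(\dot a-u\cdot n),\\
\frac d{dt}\int\chi\ell\,u\cdot n=\int_{\{\ell>0\}}\chi\big((u\cdot n)(\dot a-u\cdot n)-P\big).
\end{gather*}
In particular $m$ has a continuous representative. For smooth $a$ it follows that
\begin{equation}\label{Jtt}
\ddot J=\ddot a\,m+\int_{\{\ell>0\}}\chi\big((u\cdot n-\dot a)^2+P\big).
\end{equation}

Let $t_1<t_2$, and let $a$ be affine with $a(t_i)$ slightly less than $z_0(t_i)\cdot n$. Then $J$ is convex by \eqref{Jtt}, and it vanishes near $t_1$ and $t_2$. So it vanishes almost everywhere in between. By the first inclusion in \eqref{trap}, this forces $a(t)\le z_0(t)\cdot n$ on $[t_1,t_2]$. Hence $z_0\cdot n$ is concave. Taking $n=e_\pm$, we see that $z_0$ is locally Lipschitz and that $G\cdot e_\pm$ are nonpositive measures. This gives \eqref{cone}.

Now let $a=z_0\cdot n+R$ with $R\le4\delta$, and apply \eqref{Jtt} to mollifications $a_k$ of $a$. Then $a_k\to a$ and $m_k\to m$ locally uniformly, $\dot a_k\to\dot a$ boundedly almost everywhere, and $\ddot a_k\rightharpoonup G\cdot n$ as measures. In the limit we obtain \eqref{vir} with $n$ in place of $e$. We have $0\le J\le CR^4$ and $0\le m\le CR^3$. Adding the identities for $n=e_+$ and $n=e_-$ gives \eqref{morrey}.
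\end{proof}

\subsection{The blow-up limits}

\begin{proposition}\label{blow}
Let $K$ be a sector of opening $\theta\in(0,\pi)$. Consider a sequence of weak solutions on $I=(-4,4)$ that satisfy \eqref{trap} for all $t\in I$, with continuous vertices, with this $K$, and with $\eps_j\to0$, $r_j\to\infty$. Suppose that $\sup_j|G_j|(I)<\infty$. Then there is a constant $\gamma\ge0$ such that, along a subsequence,
\[
G_j\rightharpoonup-\gamma e\,dt\quad\text{on }I,\qquad
v_j\to\pm\sqrt\gamma\,V\quad\text{locally uniformly in }K\times I .
\]
If $\theta\ne2\pi/3$, then $\gamma=0$ and the second limit is $0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Compactness.} By \eqref{morrey}, for each $\eta$ and $R$ and all large $j$,
\begin{equation}\label{bound}
\int\eta\int_{B_R}\chi_j\big(|v_j|^2+P_j\big)\le C_\eta(R^3+R^4).
\end{equation}
Let $K'\Subset K''\Subset K$. For large $j$ these sets lie in the fluid at all times. By \eqref{frame} and the interior estimates for harmonic functions, the variation of $t\mapsto v_j(\cdot,t)\in C^1(K')$ over an interval $A$ is at most
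\begin{equation}\label{var}
C\int_A\int_{K''}H_j\,d\xi\,dt+C|G_j|(A).
\end{equation}
Together with \eqref{bound}, this shows that $v_j$ is locally bounded in $K\times I$, uniformly in $j$. By Helly's theorem, a subsequence converges for every $t$, locally uniformly in $K$, to a harmonic and curl free field $v$.

We may also assume that $G_j\rightharpoonup G$ on $I$ and $H_j\rightharpoonup H$ on $K\times I$, as measures. For each $\eta$ the harmonic functions $\bar H_j$ then converge locally uniformly in $K$. Hence so do the $\bar P_j$, and
\begin{equation}\label{limit}
\nabla\bar H=\int\eta'v\,dt-\bar G,\qquad \bar P=\bar H-\tfrac12\overline{|v|^2}\ge0\qquad\text{in }K .
\end{equation}
By Fatou's lemma,
\begin{equation}\label{bound2}
\int_{K\cap B_R}\big(\overline{|v|^2}+\bar P\big)\le C_\eta(R^3+R^4)\qquad\text{for all }R>0 .
\end{equation}

\emph{Step 2. The velocity.} We have $\chi_j\to1_K$ and $\chi_jv_j\to1_Kv$ almost everywhere, and $\chi_jv_j$ is bounded in $L^2_{loc}(\C\times I)$. So the first equation of \eqref{frame} gives $\dv(1_Kv)=0$ in $\C$ for almost every $t$. Thus $v$ is the gradient of a harmonic function that has finite Dirichlet integral on bounded parts of $K$ and satisfies the Neumann condition on the sides. With $\lambda=\pi/\theta>1$, separation of variables gives
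\[
v=\sum_{k\ge1}a_k(t)\,\nabla\Big(\rho^{k\lambda}\cos k\lambda\big(\vartheta+\tfrac\theta2\big)\Big),\qquad
\int_{K\cap B_R}\overline{|v|^2}=\sum_{k\ge1}\frac{k\pi}2\,\overline{a_k^2}\,R^{2k\lambda}.
\]
Letting $R\to0$ and $R\to\infty$ in \eqref{bound2}, we find that $a_k=0$ unless $3\le2k\lambda\le4$. Therefore
\[
v=a(t)\,\nabla(\rho^\lambda\sin\lambda\vartheta),\qquad\text{and } a=0\text{ if }\lambda<3/2 .
\]

\emph{Step 3. The pressure.} Integrate \eqref{limit}. The constant of integration vanishes by \eqref{bound2} with $R\to0$. So
\[
0\le\bar P=\Big(\int\eta'a\,dt\Big)\rho^\lambda\sin\lambda\vartheta-\bar G\cdot\xi-\tfrac12\lambda^2\,\overline{a^2}\,\rho^{2\lambda-2}\qquad\text{in }K .
\]
If $\lambda>3/2$, take $\vartheta=0$ and let $\rho\to\infty$. This gives $a=0$. If $\lambda=3/2$, let $\rho\to\infty$ along a ray on each side of the bisector. This gives $\int\eta'a=0$ for every $\eta$, so $a$ is constant.

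Put $\gamma=\frac94a^2$. In all cases $v=\pm\sqrt\gamma\,V$, with $\gamma=0$ unless $\theta=2\pi/3$. Let $\Gamma=-\bar G-\gamma e$. By \eqref{V},
\begin{equation}\label{PG}
\bar P=\Gamma\cdot\xi+\gamma\big(\xi\cdot e-\tfrac12\rho\big),\qquad
\bar P+(v\cdot e)^2=\Gamma\cdot\xi+\tfrac12\gamma\,\xi\cdot e .
\end{equation}
The term $\gamma(\xi\cdot e-\frac12\rho)$ vanishes on the sides of $K$. Hence $\Gamma\cdot\xi\ge0$ on both sides, and so on all of $K$.

\emph{Step 4. The balance of momentum.} Let $\Delta=K\cap\{\xi\cdot e<1\}$. This is a triangle with centroid $\frac23e$. Take $R=1$ in \eqref{vir}. By \eqref{trap}, $J_R$ converges uniformly in $t$ to a constant, and $m_R$ converges uniformly to $\frac13|\Delta|$. Fatou's lemma gives
\[
\int_\Delta\big(\bar P+(v\cdot e)^2\big)\le-\tfrac13|\Delta|\,\bar G\cdot e .
\]
By \eqref{PG} this reads
\[
\tfrac23\,\Gamma\cdot e+\tfrac13\gamma\ \le\ \tfrac13\,\Gamma\cdot e+\tfrac13\gamma .
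\]
So $\Gamma\cdot e\le0$. The linear function $\Gamma\cdot\xi$ is nonnegative on $K$ and vanishes at the interior point $e$, so $\Gamma=0$. Since $\eta$ was arbitrary, $G=-\gamma e\,dt$.

\emph{Step 5. Uniform convergence.} We now have $H=\gamma\,\xi\cdot e\,d\xi\,dt$. Together with \eqref{cone}, this shows that the upper limit of \eqref{var} is at most $C|A|$ for every compact interval $A\subset I$. Hence the convergence of $v_j$ is locally uniform in $t$.
\end{proof}

We apply this proposition after the rescaling
\begin{equation}\label{scale}
z=\sigma z',\qquad t=t_0+\tau t',\qquad u'=(\tau/\sigma)u,\qquad P'=(\tau/\sigma)^2P .
\end{equation}
It preserves weak solutions and multiplies the mass of $G$ by $\tau/\sigma$.

Let $A_\tau=(t_0-\tau,t_0+\tau)$. For $|G|$-almost every $t_0$ we have $\liminf_{\tau\to0}|G|(A_\tau)/\tau>0$. At such a point there are arbitrarily small $\tau$ with
\begin{equation}\label{double}
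0<|G|(A_{4\tau})\le16\,|G|(A_\tau),
\end{equation}
since otherwise $|G|(A_\tau)=O(\tau^2)$. For such $\tau$ we choose $\sigma=\tau|G|(A_\tau)$, which tends to $0$ with $\tau$. The rescaled measure has mass $1$ on $(-1,1)$ and mass at most $16$ on $(-4,4)$. We call this a \emph{normalized rescaling}. By \eqref{cone}, a sequence of normalized rescalings to which Proposition~\ref{blow} applies has $\gamma>0$.

\subsection{The sectors that cannot be kept}
We need the following consequence of the minimum principle.

\begin{lemma}\label{hopf}
Let $f$ be continuous, positive and superharmonic in $K\cap B_r$, and let $\mu>\pi/\theta$. Then $f\ge c\rho^\mu\cos\mu\vartheta$ for $\rho\le r/2$ and $|\vartheta|\le\pi/(2\mu)$, with some $c>0$.
\end{lemma}

\begin{proof}
The right side is harmonic and vanishes on the sides of the smaller sector. For small $c$ the inequality holds on the arc $\rho=r/2$.
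\end{proof}

\begin{proposition}\label{gap}
Consider weak solutions as in Lemma~\ref{virial}.

1. If $\theta-\eps>\pi/2$, then $G$ does not vanish identically.

2. If $\theta\ne2\pi/3$, there is $\eps(K)>0$ such that $G=0$ whenever $\eps\le\eps(K)$.
\end{proposition}

\begin{proof}
If $G=0$, then \eqref{morrey} gives $\int_{K_{-\eps}\cap B_R}\bar P\le CR^4$. But $\bar P=\bar H-\frac12\overline{|v|^2}$ is continuous, positive and superharmonic in $K_{-\eps}\cap B_r$. If $\theta-\eps>\pi/2$, Lemma~\ref{hopf} bounds the same integral below by $cR^{2+\mu}$ with $\mu<2$. This is a contradiction for small $R$.

If part 2 fails, there are solutions with $\eps_j\to0$ and $G_j\ne0$. Apply to each of them a normalized rescaling, with $\tau$ so small that the rescaled solution satisfies \eqref{trap} on $(-4,4)$ with radius at least $j$. Then Proposition~\ref{blow} applies and $\gamma>0$, contrary to $\theta\ne2\pi/3$.
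\end{proof}

\begin{proposition}\label{trough}
Let $S$ be a closed sector with vertex $0$ and opening less than $\pi$. No regular solution satisfies
\begin{equation}\label{air}
z_0(t)\in\Sigma(t),\qquad B_r\setminus S\subset\Omega(t)-z_0(t)
\end{equation}
for all $t$ in an interval, with $z_0(t)$ continuous.
\end{proposition}

\begin{proof}
Fix $t$, and put $u_0=u(z_0(t),t)$ and $w=z_0(t+h)-z_0(t)-hu_0$. By Lemma~\ref{reg} there are surface trajectories through $(z_0(t),t)$ and through $(z_0(t+h),t+h)$. Since $u$ is continuous, they give points
\[
z_0(t)+hu_0+o(h)\in\Sigma(t+h),\qquad z_0(t+h)-hu_0+o(h)\in\Sigma(t).
\]
By \eqref{air}, both $w$ and $-w$ lie within $o(h)$ of $S$. As $S$ has opening less than $\pi$, it follows that $w=o(h)$. Thus $\dot z_0=u(z_0(t),t)$.

Consequently $v$ and $H$ are continuous and vanish at $\xi=0$. By \eqref{frame}, with $G$ understood as a distribution, $\nabla\bar H=\int\eta'v\,dt-\bar G$ is bounded in $B_r\setminus S$. So $\bar P\le\bar H\le C\rho$ there. This contradicts Lemma~\ref{hopf}, in which we can now take $\mu<1$.
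\end{proof}

\subsection{Completing the proof of Theorem~\ref{th:class}}
Part 2 follows from Proposition~\ref{trough}. We turn to part 1. For each $t_0\in I$ and each small $\eps$, condition \eqref{trap} holds for all $t$ near $t_0$, with the fixed sector $K(t_0)$ and a fixed radius. So Lemma~\ref{virial} applies near $t_0$. Proposition~\ref{blow} applies to any sequence of rescalings \eqref{scale} at $t_0$ with $\sigma,\tau\to0$ for which the rescaled measures are bounded.

Let $I'=\{t\in I:\theta(t)\ne2\pi/3\}$, an open set. By Proposition~\ref{gap}, $G=0$ and $\theta\le\pi/2$ on $I'$. Since $\theta$ is continuous, $I'$ is also closed in $I$. So either $I'=I$, which is case (F), or $\theta\equiv2\pi/3$.

Suppose that $\theta\equiv2\pi/3$. By part 1 of Proposition~\ref{gap}, $G$ does not vanish on any subinterval. If $G$ had an atom at $t_0$, its normalized rescalings would converge to a Dirac mass, contrary to Proposition~\ref{blow}. So $z_0\in C^1$.

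Write $G=\omega|G|$ with $|\omega|=1$. Then $|G|$-almost every $t_0$ is a Lebesgue point of $\omega$ with respect to $|G|$ and admits normalized rescalings. By \eqref{double}, their limit is a nonnegative measure times $\omega(t_0)$. It also equals $-\gamma e(t_0)\,dt$ with $\gamma>0$. Hence $\omega=-e$.

For Lebesgue-almost every $t_0$, the rescalings with $\sigma=\tau^2$ satisfy $G'\rightharpoonup-\gamma(t_0)e(t_0)\,dt'$ as $\tau\to0$, with bounded mass. By Proposition~\ref{blow}, every sequence $\sigma\to0$ has a subsequence along which
\[
\sigma^{-1/2}v(\sigma\xi,t_0)\to\pm\sqrt{\gamma(t_0)}\,V(\xi)
\]
locally uniformly in $K(t_0)$. The left side is continuous in $\sigma$, so only one sign occurs. This proves \eqref{asym}.

Finally, if the flow is symmetric, then $v$ is tangent to the bisector at points of the bisector. The field $V$ is nonzero and normal to the bisector there. So every limit in Proposition~\ref{blow} has $\gamma=0$. There are then no normalized rescalings, that is, $G=0$. This excludes (S). \qed

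\section{The proof of Theorem~\ref{th:generic}}\label{proof2}

Call a sector \emph{forbidden} if $\pi/2<\theta<\pi$ and $\theta\ne2\pi/3$. For each forbidden $K$, choose $\eps_K\le\eps(K)$ such that $\theta-\eps_K>\pi/2$ and Lemma~\ref{virial} applies. By Proposition~\ref{gap}, no weak solution satisfies \eqref{trap} with $(K,\eps_K)$, a fixed radius and a continuous vertex on an interval.

Choose countably many forbidden sectors $K^n$, with $\eps_n=\eps_{K^n}$, such that the sides of every forbidden sector are within an angle $\eps_n/4$ of the sides of some $K^n$. Then every crest with a forbidden tangent sector satisfies \eqref{trap} with $(K^n,\eps_n)$ and $r=1/k$, for some $n$ and $k$.

Let $B$ be a closed disc with rational center and radius $1/(4k)$. Let $F$ be the set of times $t$ for which some $z_0\in B$ satisfies \eqref{trap} with $(K^n,\eps_n,1/k)$.

The set of such pairs $(z_0,t)$ is closed. Indeed, consider a point $\xi\in B_{1/k}$ that lies in $K^n_{-\eps_n}$, or outside the closure of $K^n_{\eps_n}$. Condition \eqref{trap} gives a fixed lower bound for the distance from $z_0+\xi$ to $\C\setminus\Omega(t)$, or to $\Omega(t)$, respectively. These distances are continuous, so the bounds pass to limits.

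For each $t\in F$ the point $z_0$ is unique. If $z_0$ and $z_0'$ both qualify, then $\pm(z_0-z_0')$ lie in the closure of $K^n_{\eps_n}$, whose opening is less than $\pi$. So $z_0=z_0'$.

It follows that $F$ is closed and that $z_0$ is continuous on $F$. By the first paragraph, $F$ contains no interval. The times at which a forbidden crest exists thus lie in a countable union of closed nowhere dense sets, and Baire's theorem proves the first assertion.

For the second assertion, note that a corner with $\theta>\pi$ satisfies \eqref{air} with $r=1/k$ for some $k$, and with $S$ in a fixed countable family. Condition \eqref{air} is closed and determines $z_0\in B$ uniquely, for the same reasons as above. We conclude in the same way, using Proposition~\ref{trough}. \qed

\section{The proof of Theorem~\ref{th:life}}\label{proof3}

By scaling we may assume that $g=T_0=1$. All constants in this section are universal. By Lemma~\ref{deep} and \eqref{T0}, for every disc $B$ of radius $R$ and every $t$,
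\begin{equation}\label{ball}
\int_{\Omega(t)\cap B}|u|^2\le C(1+R).
\end{equation}
Since $z_0(t)$ lies on the surface and falls freely,
\begin{equation}\label{fall}
D(t)\ge\tfrac12t^2-t-1 .
\end{equation}
Put
\[
D^*(t)=\max_{0\le s\le t}D(s),\qquad Q(t)=\int_0^tD(s)\,ds .
\]

\subsection{The potential on the deep part of the surface}
Along a trajectory $z(s)$ in the fluid, \eqref{bern} gives
\[
\frac d{ds}\phi(z(s),s)=\tfrac12|\dot z|^2-y-P .
\]
Among paths with $y(0)=y_0$ and $y(t)=y_1$, the integral $\int_0^t(\frac12\dot y^2-y)\,ds$ is least for the path with $\ddot y=-1$. Its least value is
\[
\frac{(y_1-y_0)^2}{2t}-\frac{t(y_0+y_1)}2-\frac{t^3}{24}.
\]

Let $t>0$ be a time with $D=D(t)\ge3$. Let $z\in\Sigma(t)$ have height $y_1\le-(D-2)$, and let $z_n\in\Omega(t)$ tend to $z$. By Lemma~\ref{reg}, a subsequence of the trajectories through $(z_n,t)$ converges on $[0,t]$ to a surface trajectory. Along it $P=0$, and its initial height satisfies $|y_0|\le1$. Therefore
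\begin{equation}\label{lower}
\liminf_{\Omega(t)\ni z'\to z}\phi(z',t)\ \ge\ M:=\inf\phi(\cdot,0)+\frac{(D-3)^2}{2t}+\frac{t(D-3)}2-\frac{t^3}{24}.
\end{equation}

\subsection{The potential below the surface}
Choose $w\in\Sigma(t)$ at depth greater than $D-\frac14$. For $\frac12<R<1$, the point $w-iR$ lies in $\Omega(t)$. The circle $|z-w|=R$ meets $\Sigma(t)$, because $\Sigma(t)$ is connected and unbounded and contains $w$. Follow the circle from $w-iR$ to its first point on $\Sigma(t)$. This arc lies in the fluid, and \eqref{lower} holds at its endpoint.

By \eqref{ball} and integration in $R$, the integral of $|u|$ over the arc is at most $C$ for some $R$. For that $R$,
\[
\phi(w-iR,t)\ge M-C .
\]

Now descend vertically from $w-iR$ to the point $z_*$ at depth $D^*(t)+2$. At depth $D+d$, with $d\ge\frac14$, the disc of radius $d$ lies in the fluid. The mean value property and \eqref{ball} give $|u|\le Cd^{-1/2}$ there. Hence
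\[
\phi(z_*,t)\ge M-C\sqrt{1+D^*(t)} .
\]
On the other hand, $z_*$ lies in $\Omega(s)$ for all $s\le t$. So Lemma~\ref{deep} gives
\[
\phi(z_*,t)\le\sup\phi(\cdot,0)+Q(t).
\]
Since $\osc\phi(\cdot,0)\le1$, we have proved that whenever $D(t)\ge3$,
\begin{equation}\label{key}
\frac{(D(t)-3)^2}{2t}+\frac{t\,(D(t)-3)}2-\frac{t^3}{24}\ \le\ Q(t)+C\sqrt{1+D^*(t)} .
\end{equation}

\subsection{A differential inequality for the depth}
Let $t\ge1$, and suppose that $D^*=D^*(t)\ge6$. Apply \eqref{key} at a time $t'\le t$ with $D(t')=D^*$, and use $Q(t')\le t'D^*$. This gives
\[
(D^*)^2\le C\big(t^2D^*+t^4+t\sqrt{D^*}\big).
\]
So in all cases
\begin{equation}\label{Dstar}
D^*(t)\le Ct^2\qquad\text{for }1\le t\le T .
\end{equation}

By \eqref{fall}, $D(t)-3\ge0.45\,t^2$ for large $t$. Also $\frac12(0.45)^2-\frac1{24}>\frac1{20}$, and the last term in \eqref{key} is $O(t)$ by \eqref{Dstar}. Since $Q'=D$, there is a universal $T_1\ge1$ such that
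\[
\tfrac12\,t\,Q'(t)+\tfrac1{20}\,t^3\le Q(t)\qquad\text{for }T_1\le t\le T .
\]
Equivalently,
\[
\frac d{dt}\Big(\frac{Q}{t^2}\Big)\le-\frac1{10}.
\]
If $T>T_1$, then $Q(T_1)/T_1^2\le CT_1$ by \eqref{Dstar}. Since $Q\ge0$, it follows that $T\le T_1+10\,CT_1$. \qed

\section{The proof of the corollaries}\label{proof4}

\begin{proof}[Proof of Corollaries \ref{cor:forever} and \ref{cor:wall}]
By Lemma~\ref{reg} and Theorem~\ref{th:class}, a persistent corner of a deep water wave satisfies (F) or (S). In case (F) the vertex falls freely, and Theorem~\ref{th:life} shows that it cannot do so for all time. At a wall the flow is symmetric, so only (F) is possible, and $2\beta\le\pi/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wu}]
We check that such a solution on $[0,T]$ is a deep water wave with a freely falling surface particle. We use the notation and the construction of \cite[\S6]{wu}, applied on finitely many successive time intervals.

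The functions $U=\bar u\circ\Psi$, $\Psi$ and $\mathfrak P=P\circ\Psi$ are continuous on the closed lower half plane and are $C^1$ in its interior. They are limits of smooth solutions for which $Z_t$, $Z_{tt}$, $D_{\alpha'}Z_t$, $A_1$ and $b_{\alpha'}$ are uniformly bounded. The maximum principle, applied to the holomorphic functions $\bar u$, $\bar u_z$ and $\bar u_t$ in the conformal variable, shows that $u$, $\nabla u$ and $\nabla P$ are bounded.

The surface is parametrized by trajectories $z(\alpha,t)=Z(h(\alpha,t),t)$, so it stays in a horizontal strip. Let $d(t)$ be the distance from an interior trajectory to the surface. The segment to a nearest surface point lies in the fluid, so $|\dot d|\le\|\nabla u\|_{L^\infty}d$. Thus interior trajectories stay in $\Oc$.

The pressure is given by
\[
\mathfrak P=-y'+\tfrac12\big(K_{y'}*|Z_t|^2-|U|^2\big),
\]
where $K_{y'}$ is the Poisson kernel. The harmonic function $\operatorname{Im}\Psi-y'$ is bounded on the real line, and it grows sublinearly because $\Psi_{z'}\to1$ at infinity. So it is bounded, and hence $P+y$ is bounded. The minimum principle gives $P>0$. The solution is therefore a deep water wave.

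For the smooth approximating solutions, the basic evolution equations of \cite[\S2]{wu} give
\[
|z_{tt}+i|=\frac{A_1}{|Z_{,\alpha'}|}\circ h,\qquad
\partial_t\Big(\frac1{Z_{,\alpha'}}\circ h\Big)=\Big(\frac{b_{\alpha'}-D_{\alpha'}Z_t}{Z_{,\alpha'}}\Big)\circ h .
\]
Gronwall's inequality and passage to the limit yield
\[
|z_{tt}(\alpha,t)+i|+\Big|\frac1{Z_{,\alpha'}}(h(\alpha,t),t)\Big|\le C\Big|\frac1{Z_{,\alpha'}}(\alpha,0)\Big| .
\]
So a singular point stays singular and falls freely, as was shown in \cite{ag1}. Theorem~\ref{th:life} now gives $T\le CT_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ag1} S. Agrawal, \emph{Rigidity of singularities of 2D gravity water waves}, J. Differential Equations 268 (2020); arXiv:1807.05458.

\bibitem{ag2} S. Agrawal, \emph{Uniform in gravity estimates for 2D water waves}, arXiv:2301.04599.

\bibitem{ad} T. Alazard and J.-M. Delort, \emph{Global solutions and asymptotic behavior for two dimensional gravity water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

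\bibitem{aft} C. J. Amick, L. E. Fraenkel and J. F. Toland, \emph{On the Stokes conjecture for the wave of extreme form}, Acta Math. 148 (1982).

\bibitem{splash} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, \emph{Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. 178 (2013).

\bibitem{ceg1} D. C\'ordoba, A. Enciso and N. Grubic, \emph{Local wellposedness for the free boundary incompressible Euler equations with interfaces that exhibit cusps and corners of nonconstant angle}, arXiv:2107.09751.

\bibitem{ceg2} D. C\'ordoba, A. Enciso and N. Grubic, \emph{Finite-time singularity formation for angled-crested water waves}, arXiv:2303.00027.

\bibitem{dpy} L. Du, Y. Pu and C. Yang, \emph{Nonexistence of cusp singularities for gravity waves of extreme form}, arXiv:2611.11776.

\bibitem{grant} M. A. Grant, \emph{Standing Stokes waves of maximum height}, J. Fluid Mech. 60 (1973).

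\bibitem{iptt} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.

\bibitem{ip} A. D. Ionescu and F. Pusateri, \emph{Global solutions for the gravity water waves system in 2d}, Invent. Math. 199 (2015).

\bibitem{kw} R. H. Kinsey and S. Wu, \emph{A priori estimates for two-dimensional water waves with angled crests}, Camb. J. Math. 6 (2018).

\bibitem{lp} J.-G. Liu and R. L. Pego, \emph{In search of local singularities in ideal potential flows with free surface}, arXiv:2108.00445.

\bibitem{lh} M. S. Longuet-Higgins, \emph{On the forming of sharp corners at a free surface}, Proc. Roy. Soc. London A 371 (1980).

\bibitem{pp} W. G. Penney and A. T. Price, \emph{Finite periodic stationary gravity waves in a perfect liquid}, Philos. Trans. Roy. Soc. London A 244 (1952).

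\bibitem{plot} P. I. Plotnikov, \emph{Proof of the Stokes conjecture in the theory of surface waves}, Stud. Appl. Math. 108 (2002); Russian original 1982.

\bibitem{sid} T. C. Sideris, \emph{Spreading of the free boundary of an ideal fluid in a vacuum}, J. Differential Equations 257 (2014).

\bibitem{stokes} G. G. Stokes, \emph{Considerations relative to the greatest height of oscillatory irrotational waves which can be propagated without change of form}, Mathematical and Physical Papers I, Cambridge, 1880.

\bibitem{toland} J. F. Toland, \emph{On the existence of a wave of greatest height and Stokes's conjecture}, Proc. Roy. Soc. London A 363 (1978).

\bibitem{vw} E. Varvaruca and G. S. Weiss, \emph{A geometric approach to generalized Stokes conjectures}, Acta Math. 206 (2011).

\bibitem{wu97} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 2-D}, Invent. Math. 130 (1997).

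\bibitem{wu} S. Wu, \emph{Wellposedness of the 2D full water wave equation in a regime that allows for non-$C^1$ interfaces}, Invent. Math. 217 (2019). Section and theorem numbers refer to the arXiv version of March 2018.

\end{thebibliography}

\end{document}
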